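# Large values of the zeta function on every short segment of the critical line: the optimal range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F(T;H)=\max_{|t-T|\le H}|\zeta(\frac12+it)|$. On the Riemann hypothesis we prove
$$F(T;H)\ge \exp\Big((\sqrt2-o(1))\sqrt{\log H/\log\log H}\Big)$$
for $c\log\log\log T\le H\le T/2$, with any fixed $c>1/\pi$. We prove unconditionally that this fails for every $c<1/\pi$. The constant $\sqrt2$ is new even for the interval $[T,2T]$, where it holds unconditionally.

## 1. Introduction

We write $\log_k$ for the $k$-fold iterated logarithm and RH for the Riemann hypothesis.

### Previous results

The method of Balasubramanian and Ramachandra [BR, B] gives unconditionally
$$\log F(T;H)\ge c_0\sqrt{\log H/\log_2H}\qquad(\log_2T\ll H\le T/10).\tag{1}$$
The constant is stated as $3/4$ in [B] and corrected to $0.530\ldots$ in [S]. For the interval $[T,2T]$, Soundararajan [S] obtained $c_0=1-o(1)$. To our knowledge this is the best constant known for a prescribed segment.

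For the maximum over all of $[1,T]$, Bondarenko and Seip [BS] gained a factor $\sqrt{\log_3T}$, and de la Bretèche and Tenenbaum [BT] improved their constant. Their positivity argument does not place the large value in a prescribed segment. We do not improve that global bound.

Karatsuba [Ka] asked whether $F(T;H)\ge1$ for $H\ge\log_3T$. On RH, Korolev [K1] proved $F(T;H)\ge A$ for each fixed $A$ and $H\ge\pi^{-1}\log_3T+c(A)$. In [K2] he proved the following bounds, also on RH.

| Range | Lower bound for $\log F(T;H)$ |
|---|---|
| $(\log_2T)^{1/(2m)}\le H\le\log_2T$, fixed integer $m\ge1$ | $0.05\sqrt{\log H}\,(2m\log_2H)^{-m}$ |
| $H\ge(\log_3T)^{2+\varepsilon}$ | $\sqrt{\log H}\exp(-c(\log_2H)^{1-\varepsilon/2})$ |
| $H\ge(\log_3T)^{2}$ | $(\log H)^{0.4686\ldots-\varepsilon}$ |
| $H\ge(\log_3T)^{1+\varepsilon}$ | $\frac12\exp((\log_2H)^{\varepsilon/2})$ |

Konyagin and Korolev [KK] later replaced the constant $A$ of [K1] by an explicit growing function, using an effective simultaneous approximation lemma for logarithms of primes. We have not had access to the full text of [KK] and do not quote its rate. For comparison, the lemmas of this kind known to us align the primes $p\ll\log L$ within an interval of length $L$, and these primes contribute only $O(\sqrt{\log L}/\log_2L)$.

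### New results

**Theorem 1.** *Let $\varepsilon>0$, $L\ge L_0(\varepsilon)$, $T\ge100$ and $H\le T/2$. Suppose that either*

*(a) RH holds and $H\ge\pi^{-1}\log_3T+L$, or*

*(b) $H\ge\pi^{-1}\log_2T+L$.*

*Then*
$$\log F(T;H)\ge(\sqrt2-\varepsilon)\sqrt{\frac{\log L}{\log_2L}}.$$
*In case (a) the same lower bound holds for $\sup_{|t-T|\le H}(\pm\pi S(t))$ with either sign, where $\pi S(t)=\operatorname{Im}\log\zeta(\frac12+it)$.*

Fix $c>1/\pi$ and take $L=(1-1/(\pi c))H$. On RH we obtain, as $T\to\infty$,
$$\log F(T;H)\ge(\sqrt2-o(1))\sqrt{\frac{\log H}{\log_2H}}\qquad(c\log_3T\le H\le T/2).\tag{2}$$
This improves all four bounds of [K2], both in range and in order of magnitude. Part (b) raises the constant in (1), and Soundararajan's constant for $[T,2T]$, to $\sqrt2-o(1)$.

The next theorem shows that the range in (2) is optimal. Put
$$\omega(H)=\frac2\pi\arcsin\frac1{\cosh\pi H}=\frac4\pi\arctan e^{-\pi H}.$$
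Then $e^{-\pi H}\le\omega(H)\le\frac4\pi e^{-\pi H}$ and $|\omega'(H)|\le2$.

**Theorem 2 (unconditional).** *Let $T$ be sufficiently large, and let $H>0$ satisfy $(\log T)^{\omega(H)/2}\ge(\log_2T)^8$. Then there is $t\in[1.4T,1.6T]$ with*
$$\log F(t;H)\le-\frac{(\log T)^{\omega(H)/2}}{(\log_2T)^7}.$$
*In particular, for $H=\pi^{-1}(\log_3T-\log_4T)-1$ there is such a $t$ with $F(t;H)\le1/\log T$.*

So the constant $1/\pi$ cannot be lowered, either in (2) or in [K1]. Below the threshold, the exponent in Theorem 2 is correct up to a factor $2$.

**Theorem 3.** *Assume RH. There is an absolute constant $C$ such that, for large $T$ and $1/\log_2T\le H\le T/2$,*
$$\log F(T;H)\ge-C\,\big(1+\omega(H)\log_2T\big)(\log T)^{\omega(H)}.$$

For fixed $H$, the unconditional lower bound in [Ka] has order $-\log T$.

**Corollary 4.** *Assume RH. Let $\ell(T,V)$ be the greatest length of a subinterval of $[T,2T]$ on which $|\zeta(\frac12+it)|\le e^{-V}$. For each fixed real $V$,*
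$$\ell(T,V)=\tfrac2\pi\log_3T+O_V(\log_4T).$$
*Uniformly for $\log_2T\le V\le\log T$,*
$$\ell(T,V)=\frac2\pi\log\frac{\log_2T}{\log V}+O(1).$$

### Methods and credit

Theorem 1 uses Soundararajan's resonance method and his weights, with two changes.

* We multiply the resonator by a smoothed form of Korolev's kernel $\exp(-\cosh\pi z)$ before shifting the contour as in Selberg's convolution formula. The kernel then localizes the integral without damping the resonating primes.
* The resonator is supported on fractions $m/n$ with $m,n\le N$. Primes occur with both exponents $\pm1$, as in the sets used for GCD sums in [BT]. Our fractions are well spaced, so no positivity argument is needed.

Theorems 2 and 3 come from one conformal map. The number $\omega(H)$ is a harmonic measure in a slit strip. Prescribing a function by means of the primes, as we do for Theorem 2, is in the spirit of Voronin's universality theorem and of [A].

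### Notation and standard facts

We put $\widehat f(\lambda)=\int_{\mathbb R} f(x)e^{-i\lambda x}dx$. By [T, Theorems 9.2 and 9.6(B)],
$$\log\zeta(s)=\sum_{|\operatorname{Im}\rho-t|\le1}\log(s-\rho)+O(\log t)\qquad(\tfrac12\le\sigma\le2,\ t\ge2),$$
where the sum has $O(\log t)$ terms.

Let $(D,B)$ be either $(\zeta,T)$ or, on RH, $(\log\zeta,\log T)$. In both cases $D(s)=\sum_k d_kk^{-s}$ for $\sigma>1$, with $0\le d_k\le1$. Moreover
$$\int_I|D(s)|\,|ds|\ll B\tag{3}$$
for every horizontal or vertical segment $I$ of length at most $1$ in the rectangle $\frac12\le\sigma\le2$, $|t-T|\le T/2$. The only singularities of $D$ in this rectangle are logarithmic and lie on its left side. After indenting at them, Cauchy's theorem applies up to that side.

## 2. A mean value formula on very short segments

**Lemma 5.** *Fix $0<\eta<1/2$. Let $L$ be large, $\pi^{-1}\log_2B+L\le H\le T/2$, and $N=L^{1/2-\eta}$. Let $\mathcal Q$ be a set of rationals $m/n$ with $1\le m,n\le N$, and let $c(q)$ be complex numbers with $\sum_{q\in\mathcal Q}|c(q)|^2=1$. Then there is a function $W\ge0$ on $\mathbb R$ such that*
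$$\int_{-H}^HW(x)\,dx=1+O_\eta(L^{-1}),\qquad \int_{-H}^HD(\tfrac12+i(T+x))W(x)\,dx=\Sigma+O_\eta(L^{-1}),$$
*where*
$$\Sigma=\sum_{k\ge1}\frac{d_k}{\sqrt k}\sum_{\substack{q,q'\in\mathcal Q\\ q'=kq}}c(q)\overline{c(q')}.$$

*Proof.* Put $\delta=1/\log T$, $a=\pi/(1+2\delta)$ and
$$K(z)=\kappa\exp(-z^2-\cosh az),$$
where $\kappa\asymp1$ is chosen so that $\int_{\mathbb R}K=1$. For $|y|\le\frac12+\delta$ we have $\operatorname{Re}\cosh a(x+iy)\ge0$, so $K(x+iy)\ll e^{-x^2}$. Shifting the contour gives $\widehat K(\lambda)\ll e^{-|\lambda|/2}$.

Fix a smooth $\phi\ge0$ supported in $[-\frac12,\frac12]$ with integral $1$, and let
$$\Phi(z)=\int K(z-Lu)\phi(u)\,du.$$
Then $\Phi$ is entire, $\Phi\ge0$ on $\mathbb R$, and $\widehat\Phi(0)=1$. For every fixed $A$,
$$\widehat\Phi(\lambda)=\widehat K(\lambda)\widehat\phi(L\lambda)\ll_Ae^{-|\lambda|/2}(1+L|\lambda|)^{-A}.\tag{4}$$
Also
$$\Phi(x+iy)\ll e^{-x^2/4}\qquad(|x|\ge L,\ |y|\le\tfrac12+\delta).\tag{5}$$
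If $x$ is real, $|x|\ge H$ and $|u|\le\frac12$, then
$$a|x-Lu|\ge\frac{\log_2B}{1+2\delta}+\frac{aL}2\ge\log_2B+1,$$
because $2\delta\log_2B\le1$. Hence $\cosh a(x-Lu)\ge\log B$, and so
$$\Phi(x)\ll B^{-1}e^{-x^2/4}\qquad(|x|\ge H).\tag{6}$$

Define
$$W(z)=\Phi(z)\sum_{q,q'\in\mathcal Q}c(q)\overline{c(q')}\,(q'/q)^{i(T+z)}.$$
On the real line $W(x)=\Phi(x)\,|\sum_q c(q)q^{-i(T+x)}|^2\ge0$. We have $\sum_{q,q'}|c(q)c(q')|\le N^2\le L$ and $L^{-1}\le q'/q\le L$. Thus $|W(z)|\le L^2|\Phi(z)|$ for $|\operatorname{Im}z|\le\frac12+\delta$.

We transform the integral of $D(\frac12+i(T+z))W(z)$ over $[-H,H]$ in three steps.

1. Extend it to $[-T/2,T/2]$. By (3) and (6) the error is $O(L^2e^{-L^2/4})$.
2. Move it to the line $\operatorname{Im}z=-\frac12-\delta$. By (3) and (5) the error is $O(BL^2e^{-T^2/16})$.
3. Extend it to that whole line. There $|D|\le\zeta(1+\delta)\ll B$, so the error is again $O(BL^2e^{-T^2/16})$.

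All three errors are $O(1/L)$. The Dirichlet series now converges absolutely. Integrating termwise and moving each term back to the real line gives
$$\sum_{k\ge1}\frac{d_k}{\sqrt k}\sum_{q,q'}c(q)\overline{c(q')}\Big(\frac{kq}{q'}\Big)^{-iT}\widehat\Phi\Big(\log\frac{kq}{q'}\Big).$$
The terms with $kq=q'$ sum to $\Sigma$.

For the other terms write $q'/q=u/v$ with positive integers $u,v\le N^2$. Since $kv\ne u$,
$$L\,|\log(kv/u)|\ge L/(2N^2)=L^{2\eta}/2.$$
By (4), those with $k\le L^2$ contribute $O_A(L^{2-2\eta A})$. For $k>L^2$ we have $kq/q'\ge k/L\ge\sqrt k$, so these terms contribute
$$\ll_A L^{3/2}\sum_{k>L^2}k^{-1}(L\log k)^{-A}.$$
Both contributions are $O(1/L)$ if $A$ is large in terms of $\eta$. This proves the second formula. The same argument with $D=1$ proves the first. ∎

## 3. Proof of Theorem 1

Fix a small $\eta>0$ and let $N=L^{1/2-\eta}$. In this section $o(1)$ refers to $L\to\infty$ and is independent of $T$ and $H$. Put $y=\log N$ and $Y=\exp((\log y)^2)$. The letter $p$ runs over the primes in $(y,Y]$. Let
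$$r_p=\frac{(1-\eta)\sqrt{y\log y}}{\sqrt p\,\log p},$$
so that $r_p\le(\log y)^{-1/2}$. The prime number theorem gives $\sum_p1/(p\log p)\sim1/\log y$ and $\sum_p1/p\ll\log_2y$. Therefore
$$M:=\sum_p\frac{r_p}{\sqrt p}\sim(1-\eta)\sqrt{\frac y{\log y}},\qquad \sum_p\Big(r_p^2+\frac{r_p}{\sqrt p}\Big)\log p\le(1-\eta)y.\tag{7}$$

We use the following consequence of (7).

> $(*)$ If $\xi_p\in\{0,1\}$ are independent random variables with $\mathbb P(\xi_p=1)\le r_p^2+r_p/\sqrt p$, then $\prod_p p^{\xi_p}\le N/Y$ with probability $1-o(1)$.

Indeed, $\sum_p\xi_p\log p$ has mean at most $(1-\eta)y$ and variance at most $y\log Y$. By Chebyshev's inequality the exceptional probability is at most $y\log Y/(\eta y-\log Y)^2=o(1)$.

Let $\mathcal Q^*$ be the set of rationals $q=\prod_p p^{e_p}$ with $e_p\in\{-1,0,1\}$, and put $r(q)=\prod_p r_p^{|e_p|}$. Let $\mathcal Q$ consist of those $q\in\mathcal Q^*$ whose numerator and denominator are both at most $N$. Put
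$$Z=\sum_{q\in\mathcal Q}r(q)^2\ \le\ Z^*=\sum_{q\in\mathcal Q^*}r(q)^2=\prod_p(1+2r_p^2).$$

**Case (a).** Take $D=\log\zeta$. For real $\theta$ take
$$c(q)=Z^{-1/2}r(q)\exp\Big(-i\theta\sum_p e_p\Big).$$
Only $k=p$ and $k=p^2$ contribute to $\Sigma$. Every term of $e^{-i\theta}\Sigma$ with $k=p$ is positive.

Fix $p$. Let $q_0\in\mathcal Q^*$ have $e_p=0$, with numerator and denominator at most $N/Y$. Each of the two pairs $(q,q')=(q_0,pq_0)$ and $(q_0/p,q_0)$ contributes $Z^{-1}r(q_0)^2r_p/\sqrt p$.

Under the probability measure $r(q)^2/Z^*$ on $\mathcal Q^*$ the exponents are independent, and $e_p$ takes each of the values $\pm1$ with probability at most $r_p^2$. Apply $(*)$ to the numerator and to the denominator. It shows that the $q_0$ above satisfy
$$\sum_{q_0}r(q_0)^2\ge(1-2r_p^2-o(1))Z^*\ge(1-o(1))Z,$$
uniformly in $p$. So the terms with $k$ prime contribute at least $(2-o(1))M$.

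A term with $k=p^2$ has $(q,q')=(q_0/p,pq_0)$ with $q_0\in\mathcal Q$. These terms total at most $\sum_p r_p^2/p=o(M)$ in absolute value. Hence $\operatorname{Re}(e^{-i\theta}\Sigma)\ge(2-o(1))M$. Since $W\ge0$, Lemma 5 gives
$$\sup_{|t-T|\le H}\operatorname{Re}\big(e^{-i\theta}\log\zeta(\tfrac12+it)\big)\ge(2-o(1))M.$$
We use this with $\theta=0$ and $\theta=\pm\pi/2$.

**Case (b).** Take $D=\zeta$ and $c(q)=Z^{-1/2}r(q)$. Choose a random pair $q=\prod p^{e_p}$, $q'=\prod p^{e_p'}$ as follows. Independently for each $p$, the pair $(e_p,e_p')$ takes the values
$$(0,0),\quad(1,1),\quad(-1,-1),\quad(0,1),\quad(-1,0)$$
with probabilities proportional to
$$1,\quad r_p^2,\quad r_p^2,\quad r_p/\sqrt p,\quad r_p/\sqrt p.$$
Then $k=q'/q$ is an integer, and the pair $(q,q')$ has probability
$$\frac{r(q)r(q')}{\sqrt k}\prod_p\Big(1+2r_p^2+\frac{2r_p}{\sqrt p}\Big)^{-1}.$$
Apply $(*)$ to the two numerators and the two denominators. Both $q$ and $q'$ lie in $\mathcal Q$ with probability $1-o(1)$. All terms of $\Sigma$ are nonnegative, so
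$$\Sigma\ge(1-o(1))\prod_p\frac{1+2r_p^2+2r_p/\sqrt p}{1+2r_p^2}=\exp\big((2+o(1))M\big).$$
Lemma 5 gives $\log F(T;H)\ge(2-o(1))M$.

Finally, (7) gives
$$2M\sim(1-\eta)\sqrt{2-4\eta}\,\sqrt{\log L/\log_2L}.$$
Taking $\eta$ small in terms of $\varepsilon$ completes the proof in both cases. ∎

## 4. The conformal map and the proof of Theorem 3

Let $\Pi=\{z:0<\operatorname{Im}z<\frac12\}$. For $H>0$ define, with the principal branch,
$$\Psi_H(z)=\frac2\pi\arcsin\frac{\cosh\pi z}{\cosh\pi H}\qquad(z\in\Pi).$$
Recall that $\cosh\pi(x+iy)=\cosh\pi x\cos\pi y+i\sinh\pi x\sin\pi y$. So the argument of the arcsine lies in the right half-plane and avoids $[1,\infty)$. Its imaginary part has the sign of $x$. Thus $\Psi_H$ is holomorphic in $\Pi$ and extends continuously to $\overline\Pi$. It has the following properties.

* **(P1)** $0\le\operatorname{Re}\Psi_H\le1$, and $\Psi_H(-\bar z)=\overline{\Psi_H(z)}$.
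* **(P2)** $\operatorname{Re}\Psi_H=0$ on the line $\operatorname{Im}z=\frac12$.
* **(P3)** $\Psi_H$ is real on $[-H,H]$, and $\Psi_H(0)=\omega(H)$. For real $|x|\ge H$ we have $\operatorname{Re}\Psi_H(x)=1$.
* **(P4)** For $0\le y\le\frac12$, $\Psi_H(iy)$ is real and at least $\omega(H)-2y$.
* **(P5)** $\Psi_H'(x)\ll\omega(H)$ for real $|x|\le\frac12\min(1,H)$.

The first three are standard properties of the arcsine. The last two follow from
$$\Big|\frac d{dy}\Psi_H(iy)\Big|=\frac{2\sin\pi y}{\sqrt{\cosh^2\pi H-\cos^2\pi y}}\le2,\qquad \Psi_H'(x)=\frac{2\sinh\pi x}{\sqrt{\sinh^2\pi H-\sinh^2\pi x}}.$$

*Proof of Theorem 3.* We first note that, uniformly in $T$,
$$\int_{\mathbb R}|\log\zeta(1+i(T-x))|\,e^{-x^2}dx\ll1.\tag{8}$$
For $1<\sigma\le2$, expand $\int|\log\zeta(\sigma+i(T-x))|^2e^{-x^2}dx$ as a double series. The coefficients of $\log\zeta$ and the Fourier transform of the Gaussian are nonnegative, so the integral is largest at $T=0$. There it is $O(1)$, because $\log\zeta(\sigma+ix)\ll1+|\log|x||$. Fatou's lemma and the Cauchy–Schwarz inequality give (8).

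Put $\Lambda=\log_2T$, $\omega=\omega(H)$ and $K_1(z)=\exp(-z^2-\Lambda\Psi_H(z))$. Integrate $K_1(z)\log\zeta(\frac12+i(T-z))$ around the rectangle $|\operatorname{Re}z|\le T/2$, $0\le\operatorname{Im}z\le\frac12$.

The top side contributes $O(1)$ by (P2) and (8). The vertical sides contribute $O(1)$ by (P1) and (3). For real $|x|\ge H$ we have $|K_1(x)|=e^{-x^2}/\log T$, so by (3) this part of the bottom side also contributes $O(1)$. Since $K_1>0$ on $[-H,H]$, taking real parts gives
$$\log F(T;H)\int_{-H}^HK_1(x)\,dx\ \ge\ \int_{-H}^HK_1(x)\log|\zeta(\tfrac12+i(T-x))|\,dx\ \ge\ -C_1$$
with an absolute constant $C_1>0$.

By (P5), $K_1(x)\gg e^{-\Lambda\omega}$ for $|x|\le\frac12\min(1,H,1/(\Lambda\omega))$. This minimum is $\gg1/(1+\Lambda\omega)$, because $H\ge1/\Lambda$, and $\omega\gg1$ when $H\le1$. Hence $\int_{-H}^HK_1\gg e^{-\Lambda\omega}/(1+\Lambda\omega)$, and the theorem follows. ∎

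## 5. Proof of Theorem 2

We use two published results.

**Ingham [I].** For fixed $5/8<\vartheta<1$, the interval $(x,x+x^\vartheta]$ contains $(1+o(1))x^\vartheta/\log x$ primes. In particular, the set $P_n$ of primes in $(n^3,(n+1)^3]$ satisfies $|P_n|\gg n^2/\log n$ for $n\ge n_0$.

**Bettin, Chandee and Radziwiłł [BCR, Theorem 1].** Let $\phi$ be a fixed smooth function supported in $[1,2]$, let $N=T^\vartheta$ with $\vartheta<17/33$, and let $|a_n|\le1$. With $\gamma$ denoting Euler's constant,
$$\begin{aligned}\int|\zeta(\tfrac12+iu)|^2\Big|\sum_{n\le N}\frac{a_n}{n^{1/2+iu}}\Big|^2\phi\Big(\frac uT\Big)du={}&\sum_{m,n\le N}\frac{a_m\overline{a_n}}{[m,n]}\int\Big(\log\frac{u\,(m,n)^2}{2\pi mn}+2\gamma\Big)\phi\Big(\frac uT\Big)du\\&+O\big(T^{3/20+\varepsilon}N^{33/20}+T^{1/3+\varepsilon}\big).\end{aligned}\tag{9}$$

In this section put
$$\Lambda=\tfrac12\log_2T,\qquad\omega=\omega(H),\qquad H_1=H+1/\Lambda,\qquad H_2=H+2/\Lambda.$$
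Then $e^\Lambda=\sqrt{\log T}$. The hypothesis reads $e^{\Lambda\omega}\ge(2\Lambda)^8$, and it implies $H\le\log\Lambda$. All implied constants below are absolute.

### Step 1. A function with a large negative plateau and a small Fourier transform

Let $E(z)=\exp(\Lambda\Psi_{H_2}(z)-z^2)$. By (P1) and (P2),
$$E(x+iy)\ll e^{\Lambda-x^2}\ \text{ on }\overline\Pi,\qquad E(x+\tfrac i2)\ll e^{-x^2}.\tag{10}$$
By (P1) and (P3), the function $\operatorname{Im}E(x)$ on $\mathbb R$ is odd and vanishes on $[-H_2,H_2]$. Therefore
$$G(x)=-\int_x^\infty\operatorname{Im}E(u)\,du$$
is even, decays rapidly, and equals a constant $-M_0$ on $[-H_2,H_2]$.

To evaluate $M_0=\operatorname{Im}\int_0^\infty E$, move the path to $0\to i/2\to i/2+\infty$. By (10), (P4) and the bound $\omega(H_2)\ge\omega-4/\Lambda$,
$$M_0=\int_0^{1/2}E(iy)\,dy+O(1)\gg e^{\Lambda\omega}/\Lambda.\tag{11}$$

For $\lambda>0$, integration by parts gives
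$$\widehat G(\lambda)=-\operatorname{Im}\int_{\mathbb R}E(z)\frac{\sin\lambda z}\lambda\,dz.$$
On $\overline\Pi$ we have $|\sin(\lambda z)/\lambda|\le|z|e^{\lambda\operatorname{Im}z}$. Estimating the integral on either boundary line of $\Pi$ by (10), we get
$$\widehat G(\lambda)\ll\min(e^{\lambda/2},e^\Lambda).$$

Let $k=\lceil\Lambda\rceil$ and $\tau=1/(k\Lambda)$. Convolve $G$ with the uniform probability measure on $[-\tau,\tau]$, $k$ times. The result still equals $-M_0$ on $[-H_1,H_1]$. By Fourier inversion, for $|h|\le H_1$,
$$-M_0=\int_0^\infty g(\lambda)\cos(\lambda h)\,d\lambda,\qquad g(\lambda):=\frac{\widehat G(\lambda)}\pi\Big(\frac{\sin\tau\lambda}{\tau\lambda}\Big)^k\ll\min(e^{\lambda/2},e^\Lambda).\tag{12}$$
Since $\tau\Lambda^3\ge\Lambda/2$, we also have $\int_{\Lambda^3}^\infty|g|\ll e^\Lambda\Lambda^3(\Lambda/2)^{-k}\ll1$.

### Step 2. Passing to primes

For $n\ge n_0$ let $\lambda_n$ be the mean of $\log p$ over $p\in P_n$. Then $0<\lambda_{n+1}-\lambda_n\ll1/n$ and $e^{\lambda_n}\asymp n^3$. Let $n_1$ be the least index with $\lambda_{n_1}\ge\Lambda^3$. Restricting the integral in (12) to $[\lambda_{n_0},\lambda_{n_1}]$ changes it by $O(1)$.

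On this interval replace $\cos\lambda h$ by its piecewise linear interpolant $\sum_n\psi_n(\lambda)\cos\lambda_nh$, where $\psi_n$ is the hat function at the node $\lambda_n$. On $[\lambda_n,\lambda_{n+1}]$ the interpolation error is $O(h^2/n^2)$ and $g\ll n^{3/2}$. The total error is thus $\ll h^2\sum_n n^{-3/2}\ll h^2$. Hence
$$-M_0=\sum_{n=n_0}^{n_1}c_n\cos\lambda_nh+O(1+h^2),\qquad c_n:=\int_{\lambda_{n_0}}^{\lambda_{n_1}}g\psi_n\ll\frac{\min(n^{3/2},e^\Lambda)}n.$$

Expand $\cos(h\log p)$ about $\log p=\lambda_n$. The linear term has mean zero over $P_n$, so
$$\cos\lambda_nh=\frac1{|P_n|}\sum_{p\in P_n}\cos(h\log p)+O(h^2/n^2).$$
Inserting this costs another $O(h^2)$.

Define $b_p=\Lambda^{-5}c_n\sqrt p/|P_n|$ for $p\in P_n$ with $n_0\le n\le n_1$, and $b_p=0$ for all other primes. These real numbers do not depend on $h$. They vanish for $p>X:=\exp(2\Lambda^3)$. By Ingham's theorem and $\log n\ll\Lambda^3$,
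$$b_p\ll\Lambda^{-2}\min(1,e^\Lambda/\sqrt p).\tag{13}$$
By (11), $1+H_1^2=o(M_0)$. So for a small absolute constant $c_1>0$,
$$\sum_p\frac{b_p\cos(h\log p)}{\sqrt p}\le-U\quad(|h|\le H_1),\qquad U:=c_1\Lambda^{-6}e^{\Lambda\omega}.\tag{14}$$
Note that $\Lambda^2\ll U\le\sqrt{\log T}$.

### Step 3. One resonator for all shifts

By (13), $|b_p|\le1/4$ for large $T$. Choose $r(p)\in[-1,1]$ with $r(p)/(1+r(p)^2)=b_p$, so that $|r(p)|\le2|b_p|$. Extend $r$ to a multiplicative function supported on squarefree integers. Put
$$N=T^{1/10},\qquad R(t)=\sum_{n\le N}r(n)n^{-it},\qquad Z=\prod_p(1+r(p)^2),\qquad\alpha=\frac1{\log X}=\frac1{2\Lambda^3}.$$
By (13) and $\sum_{p\le X}1/p\ll\log\Lambda$,
$$\sum_pr(p)^2\ll\frac{\log T\,\log\Lambda}{\Lambda^4},\qquad\sum_p\frac{|r(p)|}{\sqrt p}\ll\sqrt{\log T}.\tag{15}$$
Both sums are $o(\alpha\log N)$. Rankin's trick therefore gives
$$\sum_{n>N}r(n)^2\le N^{-\alpha}\prod_p(1+e\,r(p)^2)=o(1).$$
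With $J=[1.4T,1.6T]$, the mean value theorem for Dirichlet polynomials now gives
$$\int_J|R(t)|^2dt\gg TZ.\tag{16}$$

Fix a smooth $\phi\ge0$ supported in $[1,2]$ and equal to $1$ on $[1.3,1.7]$. For $|h|\le H_1$ let
$$I(h)=\int_J|\zeta(\tfrac12+i(t+h))|^2|R(t)|^2dt.$$
Substitute $u=t+h$, apply (9) with $a_n=r(n)n^{ih}\sqrt{n/N}$, and multiply by $N$. Writing $\Delta=mn/(m,n)^2$, we obtain
$$I(h)\le\sum_{m,n\le N}\frac{r(m)r(n)(m/n)^{ih}}{\sqrt\Delta}\int\Big(\log\frac u{2\pi\Delta}+2\gamma\Big)\phi\Big(\frac uT\Big)du+O(T^{1/2}).$$

The inner integral is $O(\Delta^\alpha T\log T)$, since $\log\Delta\le\Delta^\alpha/\alpha$. By Rankin's trick and (15), removing the conditions $m,n\le N$ costs
$$\ll T(\log T)N^{-\alpha}\sum_{m,n}|r(m)r(n)|(mn)^\alpha\Delta^{\alpha-1/2}\le T(\log T)N^{-\alpha}\prod_p\Big(1+e^2r(p)^2+\frac{2e^2|r(p)|}{\sqrt p}\Big)\ll TN^{-\alpha/2}.$$
This error and the term $O(T^{1/2})$ are both $O(Te^{-2U})$, because $U\le\sqrt{\log T}$.

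The completed sum is $\ll T\big(|\mathcal E(0)|\log T+|\mathcal E'(0)|\big)$, where
$$\mathcal E(w)=\sum_{m,n}\frac{r(m)r(n)(m/n)^{ih}}{\Delta^{1/2+w}}=Z\prod_p\Big(1+\frac{2b_p\cos(h\log p)}{p^{1/2+w}}\Big).$$
At $w=0$ each factor is at least $1/2$, and (14) gives $0<\mathcal E(0)\le Ze^{-2U}$. By logarithmic differentiation and (15),
$$|\mathcal E'(0)|\ll\mathcal E(0)\sum_p\frac{|b_p|\log p}{\sqrt p}\ll\mathcal E(0)\log T.$$
Hence $I(h)\ll TZe^{-2U}\log T$, uniformly for $|h|\le H_1$.

Integrate over $h$ and compare with (16). There is then some $t\in J$ with
$$\int_{-H_1}^{H_1}|\zeta(\tfrac12+i(t+h))|^2dh\ll e^{-2U}(\log T)^2.\tag{17}$$

### Step 4. From the mean square to the maximum

Let $|h_0|\le H$ and $f(z)=\zeta(\frac12+i(t+h_0+z))$. Then $f$ is holomorphic and $O(T^2)$ on $|z|\le1$. Its Taylor polynomial $P$ of degree $d=\lceil\log T\rceil$ therefore satisfies
$$|f(z)-P(z)|\ll T^2\Lambda^{-d}\ll1/T\qquad(|z|\le1/\Lambda).$$
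The Legendre polynomials are bounded by $1$ on $[-1,1]$. Expanding $P(x/\Lambda)$ in them and applying Cauchy–Schwarz gives
$$|P(0)|^2\le\frac{(d+1)^2\Lambda}2\int_{-1/\Lambda}^{1/\Lambda}|P(x)|^2dx.$$
With (17) this yields $|f(0)|\ll e^{-U}(\log T)^3$, uniformly in $h_0$. Since $U\gg\Lambda^2$, for large $T$ we conclude that
$$\log F(t;H)\le-U+O(\Lambda)\le-U/2\le-(2\Lambda)^{-7}e^{\Lambda\omega}.$$
This is the asserted bound.

For $H=\pi^{-1}(\log_3T-\log_4T)-1$ we have $\omega\ge e^\pi\log_3T/\log_2T$. As $e^\pi>16$, the hypothesis of the theorem holds, and the bound gives $\log F(t;H)\le-\log_2T$. ∎

## 6. Proof of Corollary 4

For fixed $V$, Theorem 1(a) with $L$ a large constant gives $\ell(T,V)\le\frac2\pi\log_3T+O_V(1)$. This upper bound also follows from [K1]. Theorem 2 gives $\ell(T,V)\ge\frac2\pi(\log_3T-\log_4T)-2$ for large $T$.

Now let $\log_2T\le V\le\log T$. Suppose that $[t-H,t+H]\subset[T,2T]$, $H\ge1$ and $\log F(t;H)\le-V$. Theorem 3 gives $V\le C\exp(2\omega(H)\log_2t)$. Hence $e^{-\pi H}\gg\log V/\log_2T$, which is the upper bound.

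For the lower bound define $H$ by $e^{-\pi H}=16\log V/\log_2T$. If $H\le0$ there is nothing to prove. Otherwise $(\log T)^{\omega(H)/2}\ge V^8\ge(\log_2T)^8$. Theorem 2 then provides $t\in[1.4T,1.6T]$ with
$$\log F(t;H)\le-V^8(\log_2T)^{-7}\le-V.$$
Thus $\ell(T,V)\ge2H$. ∎

## References

[A] J. Andersson, *On a problem of Ramachandra and approximation of functions by Dirichlet polynomials with bounded coefficients*, arXiv:1207.4624.

[B] R. Balasubramanian, *On the frequency of Titchmarsh's phenomenon for $\zeta(s)$. IV*, Hardy–Ramanujan J. 9 (1986), 1–10.

[BR] R. Balasubramanian and K. Ramachandra, *On the frequency of Titchmarsh's phenomenon for $\zeta(s)$. III*, Proc. Indian Acad. Sci. 86 (1977), 341–351.

[BCR] S. Bettin, V. Chandee and M. Radziwiłł, *The mean square of the product of the Riemann zeta function with Dirichlet polynomials*, J. Reine Angew. Math. 729 (2017), 51–79; arXiv:1411.7764.

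[BS] A. Bondarenko and K. Seip, *Large greatest common divisor sums and extreme values of the Riemann zeta function*, Duke Math. J. 166 (2017), 1685–1701.

[BT] R. de la Bretèche and G. Tenenbaum, *Sommes de Gál et applications*, Proc. London Math. Soc. 119 (2019), 104–134.

[I] A. E. Ingham, *On the difference between consecutive primes*, Quart. J. Math. 8 (1937), 255–266.

[Ka] A. A. Karatsuba, *Zero multiplicity and lower bound estimates of $|\zeta(s)|$*, Funct. Approx. Comment. Math. 35 (2006), 195–207.

[KK] S. V. Konyagin and M. A. Korolev, *On Titchmarsh's phenomenon in the theory of the Riemann zeta function*, Proc. Steklov Inst. Math. 319 (2022), 169–188.

[K1] M. A. Korolev, *On large values of the Riemann zeta-function on short segments of the critical line*, Acta Arith. 166 (2014), 349–390.

[K2] M. A. Korolev, *On the large values of the Riemann zeta-function on the critical line – II*, arXiv:1412.6340.

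[S] K. Soundararajan, *Extreme values of zeta and $L$-functions*, Math. Ann. 342 (2008), 467–486.

[T] E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed., Oxford University Press, 1986.
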